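# On the conjugacy problem for matrices over arithmetic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether two square matrices over $\mathbb Z[t]$ are conjugate under $\mathrm{GL}_n(\mathbb Z[t])$. It works uniformly over all finitely generated domains of characteristic $0$ and Krull dimension $2$. We show that a single class in the Grothendieck group of a doubled arithmetic surface is the last obstruction to conjugacy, and we use higher class field theory to compute with this class. As a further consequence, we can decide isomorphism of torsion-free modules on arbitrarily singular affine arithmetic surfaces.

**Contents.** 1. Computing in K-groups of arithmetic curves and surfaces. 2. The obstruction to conjugacy. 3. Conclusion and outlook.

Over a field, conjugacy of matrices is decided by the rational canonical form. Over a ring there are further obstructions, and the simplest ones come from finite quotients. For example,
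$$\begin{pmatrix}0&2\\0&t\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&0\\0&t\end{pmatrix}$$
are conjugate over $\mathbb Q(t)$ but not over $\mathbb Z[t]$, since only one of them vanishes modulo $(3,t)$. Such tests are insufficient even over $\mathbb Z$, where ideal classes of number fields give non-conjugate matrices that are conjugate modulo every integer.

The conjugacy problem over $\mathbb Z$ was solved by Grunewald [Gru] and Sarkisjan [Sar]. Grunewald and Segal extended the solution to arithmetic and $S$-arithmetic groups [GS80, GS85]. Practical algorithms are given in [EHO, BHJ], and $2\times2$ matrices over $\mathbb F_q[t]$ are treated in [GI].

All these base rings have Krull dimension one. The next case is $\mathbb Z[t]$, where, to our knowledge, the problem has been open. It is an instance of the isomorphism problem for modules over finitely generated commutative rings, which also underlies the isomorphism problem for metabelian groups [BMO].

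**Main Theorem.** *There is an algorithm which, given a finitely generated domain $R$ of characteristic $0$ and Krull dimension $2$ and matrices $a,b\in M_n(R)$, decides whether $xax^{-1}=b$ for some $x\in\mathrm{GL}_n(R)$, and finds $x$ if it exists. In particular, $\mathrm{GL}_n(\mathbb Z[t])$ and $\mathrm{GL}_n(\mathbb Z[t,t^{-1}])$ have solvable conjugacy problem for all $n$.*

Even for $R=\mathbb Z[t]$, the characteristic polynomial defines a singular arithmetic surface that depends on the input, and repeated eigenvalues lead to vector bundles on it. The proof therefore has two tasks:

1. to compute in the relevant K-groups, uniformly in the surface,
2. to express conjugacy as a membership problem in these groups.

Section 1 carries out the first task. Its results are Proposition 1.5 for curves and Theorem 1.16 for surfaces. The latter rests on Wiesend's form [Wie, KS09] of the class field theory of Kato and Saito [KaS].

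Section 2 carries out the second task. We construct the obstruction class (Construction 2.1), solve the principal ideal problem for orders in products of matrix algebras (Theorem 2.4), and deduce the Main Theorem (Corollary 2.5). This last deduction follows the one used over $\mathbb Z$ by Bley, Hofmann and Johnston [BHJ].

## 1. Computing in K-groups of arithmetic curves and surfaces

Throughout, $R$ is a finitely generated domain of characteristic $0$ and dimension $2$, and $F$ is its field of fractions. A subscript $c\in R$ denotes localization at the powers of $c$.

Rings and modules are given by finite presentations. Gröbner bases over $\mathbb Z$ solve linear systems over $R$, so finitely generated $R$-modules form a computable abelian category [Pos]. We also use the standard algorithms for elimination, radicals and minimal primes [GTZ], for normalization [dJ], and for class groups, $S$-units and Riemann–Roch spaces [Coh, Hes].

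An object is found **by search** if it is known to exist and its defining properties can be verified in finite time. We say that **relations are computable** in an abelian group if, given elements $g_1,\dots,g_r$, we can compute the lattice $\{z\in\mathbb Z^r\mid\sum z_ig_i=0\}$. This decides membership in finitely generated subgroups.

### 1.1. Norm equations

Let $k$ be a global field and $S$ a finite non-empty set of places containing the archimedean ones. Let $O$ be the ring of $S$-integers, and let $\Lambda$ be an $O$-order in a central simple $k$-algebra $B$ of degree $d$.

**Lemma 1.1.** *Given an $O$-submodule $L\subseteq\Lambda$ of finite index, $x_0\in\Lambda$ and $0\ne\nu\in O$, we can decide whether $\operatorname{nrd}(x)=\nu$ has a solution $x\in x_0+L$.*

*Proof.* We run three searches in parallel.

(a) Search for a solution.

(b) Search for a real place $v$ with no solution in $B_v$, or for an ideal $\mathfrak b\neq0$ of $O$ such that $\operatorname{nrd}(x)\equiv\nu \pmod{\mathfrak b}$ has no solution in $x_0+L$.

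(c) Search for constants $\varepsilon_v>0$, $v\in S$, with $|\operatorname{nrd}x|_v\ge\varepsilon_v\|x\|_v^d$ on $B_v$. Here $\|\cdot\|_v$ is the maximum norm for a fixed basis. Such a bound is verified by real quantifier elimination if $v$ is archimedean, and otherwise by inspecting primitive vectors modulo a power of a uniformizer.

If (c) succeeds, the coordinates of all solutions are bounded at each $v\in S$, and we check the finitely many candidates. By compactness, (c) succeeds whenever every $B_v$, $v\in S$, is a division algebra.

Suppose that neither (b) nor (c) succeeds. By compactness there is a solution in $x_0+L_{\mathfrak p}$ for each completion at a prime $\mathfrak p$ of $O$. By the Hasse–Schilling–Maass theorem [Rei], $\nu=\operatorname{nrd}(y)$ for some $y\in B$. The sets
$$\{g\in \mathrm{SL}_1(B_{\mathfrak p})\mid yg\in x_0+L_{\mathfrak p}\}$$
are open and non-empty, and almost all of them equal $\mathrm{SL}_1(\Lambda_{\mathfrak p})$. Some $\mathrm{SL}_1(B_v)$ with $v\in S$ is non-compact. By strong approximation [PlR, Pra], $\mathrm{SL}_1(B)$ is then dense in the adelic points away from $S$, so some $g\in\mathrm{SL}_1(B)$ lies in all these sets. Thus $yg$ is a solution and (a) succeeds. ∎

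**Corollary 1.2.** *Given a right ideal $I\subseteq\Lambda$ of finite index, $x_0\in I$ and an ideal $\mathfrak b\ne0$ of $O$, we can decide whether $x_0+\mathfrak bI$ contains a generator of $I$.*

*Proof.* An element $x\in I$ generates $I$ if and only if $\operatorname{nrd}(x)^dO$ is the Fitting ideal of $\Lambda/I$. Either this is impossible, or it means $\operatorname{nrd}(x)\in\nu_0O^\times$ for a computable $\nu_0$. Put $e=|(O/\mathfrak b)^\times|$. For $u\in O^\times$, multiplication by $u^e$ preserves $x_0+\mathfrak bI$ and multiplies norms by $u^{ed}$. So we apply Lemma 1.1 to $\nu_0u$, where $u$ runs through representatives of $O^\times/(O^\times)^{ed}$. ∎

### 1.2. Generators and units of one-dimensional algebras

By a **one-dimensional algebra** we mean an $R$-algebra $C$, not necessarily commutative, which is finitely generated as a module and is annihilated by a non-zero element of $R$.

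**Construction 1.3.** Given such a $C$, we compute a homomorphism of $R$-algebras
$$\varphi\colon C\to\Lambda=\Lambda_0\times\Lambda_1\times\dots\times\Lambda_s$$
with nilpotent kernel $\mathfrak n$ and image of finite index. Here $\Lambda_0$ is finite. For $j\geq1$, the ring $\Lambda_j$ is a maximal order in a central simple algebra $B_j$, over a ring $O_j$ of $S_j$-integers of a global field, and $O_j$ is a finite $R$-module.

We also compute an ideal $\mathfrak a\subseteq R$ of finite index such that $\mathfrak a\Lambda\subseteq\varphi(C)$ and $\mathfrak a\Lambda_0=0$, and such that every prime of $O_j$ at which $B_j$ ramifies divides $\mathfrak aO_j$.

*Correctness of the construction.* Let $P$ be a minimal prime of $C$. Then $C/P$ is torsion-free over the image of $R$, which is a domain of dimension at most one. So $C/P$ is finite, or it is an order in a simple algebra over a global field. In the second case it has finite index in a maximal order, and its non-zero ideals have finite index. Hence $C/(P+P')$ is finite for distinct minimal primes, and $C\to\prod C/P$ has finite cokernel. Its kernel is nilpotent.

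Thus the data exist, and we find them by search. Maximality can be checked because every larger order lies in the dual lattice for the reduced trace. ∎

**Proposition 1.4.** *Given a finitely generated right $C$-module $M$, we can either find a generator of $M$ or certify that $M\not\cong C$.*

*Proof.* Let $\psi\colon M\to I=M\otimes_C\Lambda=\prod I_j$ be the natural map. For $j\ge1$, we check that $I_j$ is $O_j$-torsion-free of the same rank as $\Lambda_j$. If this fails, then $M\not\cong C$. Otherwise we identify $I_j$ with a right ideal of finite index in $\Lambda_j$.

An element $m$ generates $M$ if and only if it generates $M/\mathfrak aM$ and $\psi(m)$ generates $I$. To see sufficiency, localize at a maximal ideal of $R$. If this ideal contains $\mathfrak a$, use Nakayama's lemma. If it does not, then $\varphi$ becomes surjective with nilpotent kernel.

We have $\mathfrak a^2I\subseteq\psi(\mathfrak aM)$. So the elements $\psi(m)$ for which $m$ generates $M/\mathfrak aM$ form a union of cosets of $\mathfrak a^2I$. We list these cosets using the finite module $M/\mathfrak a^2M$. For each of them, we inspect the finite component directly and apply Corollary 1.2 to the others. ∎

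We use two published results about unit groups.

* **(GS)** Generators of an explicitly given arithmetic group can be computed [GS80]. This applies to congruence subgroups of the unit group of a $\mathbb Z$-order.
* **(CSP)** If $S$ contains a non-archimedean place, then every non-central normal subgroup of an $S$-arithmetic subgroup of $\mathrm{SL}_3(B)$ contains a congruence subgroup. This combines the normal subgroup theorem [Mar] with the triviality of the congruence kernel [BR, Rag, PR].

**Proposition 1.5.** *We can compute a finite subset of $C^\times$ which, together with $1+\mathfrak n$, generates the image of $C^\times$ in $K_1(C)$.*

*Proof.* Units lift modulo $\mathfrak n$, and the kernel of $K_1(C)\to K_1(C/\mathfrak n)$ is the image of $1+\mathfrak n$. So we may assume $C\subseteq\Lambda$. By integrality, $C^\times=C\cap\Lambda^\times$. For $j\ge1$ put
$$G_j=\{x\in\Lambda_j^\times\mid x\equiv1\bmod\mathfrak a^3\Lambda_j\}.$$
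Then $\prod G_j$ has finite index in $C^\times$, and Corollary 1.2 yields coset representatives. It remains to treat one $G_j$. If $S_j$ contains only archimedean places, we use (GS). Otherwise we drop the index $j$ and put $\mathfrak q=\mathfrak aO$.

*Claim: every $x\in G$ with $\operatorname{nrd}x=1$ is trivial in $K_1(C)$.*

Let $\Gamma\subseteq\mathrm{SL}_3(\Lambda)$ be the congruence subgroup of level $\mathfrak q$. It embeds in $\mathrm{GL}_3(C)$, with the identity in the other components. It suffices to show $\operatorname{diag}(x,1,1)\in[\Gamma,\Gamma]$. By (CSP) and strong approximation, we need only show that this matrix lies in the closure $Q_{\mathfrak p}$ of $[\Gamma_{\mathfrak p},\Gamma_{\mathfrak p}]$ for each prime $\mathfrak p$ of $O$. For $\mathfrak p\nmid\mathfrak q$, the group $\Gamma_{\mathfrak p}=\mathrm{SL}_{3d}(O_{\mathfrak p})$ is perfect.

For $\mathfrak p\mid\mathfrak q$, write $M_3(\Lambda_{\mathfrak p})=M_r(\Omega)$, where $r\ge3$ and $\Omega$ is the maximal order of a local division algebra of degree $e$. The group $Q_{\mathfrak p}$ is normal in $\mathrm{GL}_r(\Omega)$ and contains the elementary matrices of level $\mathfrak q^2$. So it contains the relative elementary group $E_r(\Omega,\mathfrak q^2\Omega)$. Modulo this group, Gaussian elimination turns our matrix into $\operatorname{diag}(\delta,1,\dots,1)$ with $\delta\in1+\mathfrak q^3\Omega$ of reduced norm $1$.

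The relative elementary group also contains the matrices
$$\operatorname{diag}\big((1+uw)(1+wu)^{-1},1,\dots,1\big),\qquad u\in\Omega,\ w\in\mathfrak q^2\Omega.$$
Their first entries include all commutators $[u,y]$ with $y\in1+\mathfrak q^3\Omega$ and $u$ a unit or a prime element. We approximate $\delta$ by products of these, as in [Rie].

Choose a prime element $\Pi$ with $\Pi^e$ central. It induces a generator $\sigma$ of the residual Galois group. Suppose $\delta\equiv1+\alpha\Pi^i\pmod{\Pi^{i+1}}$.

* If $e\nmid i$, choose a unit $u$ whose residue is not fixed by $\sigma^i$. Then $[u,1+\beta\Pi^i]$ has leading coefficient $\beta(u/\sigma^iu-1)$, which can be made equal to $\alpha$.
* If $e\mid i$, then $\operatorname{nrd}\delta=1$ forces the residue of $\alpha$ to have trace zero. So $\alpha=\sigma\beta-\beta$ for some $\beta$, and this is the leading coefficient of $[\Pi,1+\beta\Pi^i]$.

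Iterating proves the claim.

It now suffices to find elements of $G$ whose norms generate $\operatorname{nrd}(G)$. The scalars in $G$ give a computable subgroup of finite index in $O^\times$. We test each of its cosets with Lemma 1.1. ∎

### 1.3. Determinants of unipotent matrices

The group $1+\mathfrak n$ is usually not finitely generated, so it needs separate treatment. Let $\bar A$ be a commutative one-dimensional algebra.

Let $\mathfrak w\subseteq\bar A$ be a nilpotent ideal killed by a power of a prime $p$. By Noether normalization of $R/pR$, we find $\tau\in R$ such that $\mathfrak w$ is a finitely generated $\mathbb Z[s]$-module, where $s$ acts as $\tau$. The group $1+\mathfrak w$ has finite exponent.

Following Cartier, we call a polynomial $\gamma\in1+y\mathfrak w[y]$ **$p$-typical** if
$$\prod_{\zeta^\ell=1}\gamma(\zeta y)=1\quad\text{in }(\bar A\otimes\mathbb Z[\zeta_\ell])[y]$$
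for all primes $\ell\ne p$. These polynomials form a group that is stable under $y\mapsto\tau y$ and $y\mapsto y^p$. The next proof adapts the reduction of additive polynomials due to van den Dries and Kuhlmann [DK].

**Lemma 1.6.** *Given $p$-typical $\gamma_1,\dots,\gamma_r$, we can decide membership in the group $G$ generated by all $\gamma_i(\tau^j)$, $j\ge0$.*

*Proof.* For $q=\sum q_js^j\in\mathbb Z[s]$ put $(q*\gamma)(y)=\prod_j\gamma(\tau^jy)^{q_j}$. Then $G$ consists of the products $\prod_i(q_i*\gamma_i)(1)$ with $q_i\in\mathbb Z[s]$.

Put $I_k=(p,\mathfrak w)^k\mathfrak w$, which is zero for large $k$. We assume $\gamma_i\equiv1\bmod I_k$ for all $i$ and use descending induction on $k$.

The quotient $Q=I_k/I_{k+1}$ is a finitely generated $\mathbb F_p[s]$-module. Since $\gamma_i$ is $p$-typical, only monomials $y^{p^j}$ occur in the image of $\gamma_i-1$ in $Q[y]$. Let $f_i(y)$ be its further image, with coefficients in $Q/\text{torsion}\cong\mathbb F_p[s]^b$. The corresponding image of $q*\gamma_i$ is $f_i(qy)$. Call $i$ *active* if $f_i\ne0$, and in that case let $a_iy^{p^{d_i}}$ be the leading term of $f_i$.

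Consider the following equation in unknowns $q_i\in\mathbb F_p[s]$:
$$\sum_{i\text{ active}} a_iq_i^{p^{d_i}}=0.\tag{1}$$
Put $d=\max d_i$ and $r_i=q_i^{p^{d_i}}$, which is an arbitrary element of $\mathbb F_p[s^{p^{d_i}}]$. In terms of the $r_i$, the left side is a linear map between free $\mathbb F_p[s^{p^d}]$-modules of finite rank. So we can solve (1).

Suppose that (1) has a non-zero solution. Choose $h$ with $q_h\ne0$ and $d_h$ maximal. Scale and lift the solution to $\mathbb Z[s]$ so that $q_h$ is monic. Replace $\gamma_h$ by
$$\prod_{q_i\neq0}(q_i*\gamma_i)\big(y^{p^{d_h-d_i}}\big).$$
This lowers the degree of $f_h$. The new group $G'$ lies in $G$ and contains all $(q_h*\gamma_h)(\tau^j)$ for the old $\gamma_h$. Hence $G$ is the product of $G'$ and the finite group generated by the $\gamma_h(\tau^j)$ with $j<\deg q_h$. So it suffices to treat $G'$. After finitely many such steps, (1) has only the zero solution.

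Now put $N=\max_i p^{d_i}\deg q_i$, taken over the active indices. By Cramer's rule, the left side of (1) has degree at least $N-c_1$. The other terms of $\sum f_i(q_i)$ have degree at most $N/p+c_2$. Both constants are computable. Therefore an equation $w=\prod(q_i*\gamma_i)(1)$, for a given $w\in 1+I_k$, confines the active $q_i$ modulo $p$ to a computable finite set.

Let $q_*$ be a monic polynomial killing the torsion of $Q$. The inactive $q_i$ have finitely many residues modulo $(p,q_*)$. We are thus left with finitely many membership questions for the group defined by all $p*\gamma_i$ and by the $q_**\gamma_i$ with $i$ inactive. These polynomials are congruent to $1$ modulo $I_{k+1}$, so induction applies. ∎

**Proposition 1.7.** *Let $\mathfrak u\subseteq M_n(\bar A)$ be an $R$-submodule with $\mathfrak u^2\subseteq\mathfrak u$ and $\mathfrak u^\nu=0$ for some $\nu$. Then relations are computable in $\bar A^\times/\det(1+\mathfrak u)$.*

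*Proof.* Let $\mathfrak w$ now denote the nilradical of $\bar A$. Let $m\ge1$ be a multiple of $\nu!$ that kills the $\mathbb Z$-torsion of $\bar A$. Write $\mathfrak u_t$ and $\mathfrak w_t$ for the $\mathbb Z$-torsion submodules.

Since $\dim \bar A\le1$, the quotients $\mathfrak u/(\mathfrak u_t+m\mathfrak u)$ and $\mathfrak w/(\mathfrak w_t+m\mathfrak w)$ are finite. So
$$(1+\mathfrak u_t)\times(1+m\mathfrak u)\subseteq1+\mathfrak u,\qquad W=(1+\mathfrak w_t)\times(1+m\mathfrak w)\subseteq1+\mathfrak w$$
are subgroups of finite index. The determinant maps the first into the second, factor by factor. We may replace $1+\mathfrak u$ by its subgroup: add the determinants of coset representatives to the given elements, and project the resulting lattice.

The ring $\bar A/\mathfrak w$ embeds in a finite product of global and finite fields, where multiplicative relations are computable. Using this and the finite group $(1+\mathfrak w)/W$, we may assume that the given elements lie in $W$. We treat the two factors separately.

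*The torsion-free factor.* Work in $\bar A\otimes\mathbb Q$. Since $\nu!$ divides $m$, we have $\log(1+m\mathfrak u)=m\mathfrak u$. Hence
$$\log\det(1+m\mathfrak u)=\operatorname{tr}(m\mathfrak u),$$
which is a finitely generated $R$-module. So we need the $\mathbb Z$-linear relations among finitely many elements of a finitely generated $R$-module. These are obtained from their syzygies by elimination.

*The torsion factor.* This has finite exponent, so it suffices to decide membership in $\det(1+\mathfrak u_p)$ for each $p$-primary part $\mathfrak u_p$ of $\mathfrak u_t$. Choose $\tau$ as above, and let
$$\mathrm{AH}(x)=\exp\Big(\sum_{i\ge0} x^{p^i}/p^i\Big)\in1+x+x^2\mathbb Z_{(p)}[[x]]$$
be the Artin–Hasse series. Let $\epsilon$ run through finite sets of $\mathbb Z[\tau]$-generators of the powers of $\mathfrak u_p$. Filtering by these powers shows that the elements $\mathrm{AH}(\tau^j\epsilon)$ generate $1+\mathfrak u_p$. We have $\prod_{\zeta^\ell=1}\mathrm{AH}(\zeta x)=1$ for $\ell\ne p$. So the polynomials $\det\mathrm{AH}(y\epsilon)$ are $p$-typical, and Lemma 1.6 applies. ∎

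### 1.4. The Grothendieck group of a doubled surface

Let $K$ be a finite product of finite field extensions of $F$, and let $A$ be the integral closure of $R$ in $K$. Let $c\in R$ be a non-zero non-unit such that $A_c$ is regular. Put
$$X=\operatorname{Spec}A,\qquad U=\operatorname{Spec}A_c,\qquad Z=X\setminus U,$$
$$D=\{(a,a')\in A\times A\mid a\equiv a'\bmod c\}.$$
The ring $D$ is finitely generated of dimension $2$. We regard $A$-modules as $D$-modules through the first projection.

**Definition 1.8.** A finitely generated $A$-module $T$ is **distant** if $cT=T$. Equivalently, $T$ is killed by an element of $1+cR$.

A distant module is supported in the regular open subset $U$ of $\operatorname{Spec}D$. So it has projective dimension at most $2$ over $D$, and it has a computable class $[T]\in K_0(D)$. Equality in $K_0(D)$ is semi-decidable, by searching for a stable isomorphism.

**Construction 1.9.** We define a homomorphism $\partial\colon K_1(A/cA)\to K_0(D)$ by $\partial(x)=[A^n/xA^n]$, where $x\in M_n(A)$ is invertible modulo $c$.

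*Correctness of the construction.* The cokernel of $x$ is distant and $x$ is injective. So $\partial(xx')=\partial(x)+\partial(x')$. If $x\equiv1\bmod c$, then $(x,1)\in M_n(D)$ is injective with the same cokernel, so $\partial(x)=0$. Hence $\partial$ depends only on $x$ modulo $c$. It is also compatible with stabilization. ∎

We use the following cancellation theorem.

* **(Can)** Finitely generated stably free modules over a finitely generated commutative ring of dimension $2$ are free.

In rank $1$ this follows from the determinant, and in rank at least $3$ from Bass's theorem [Bas]. In rank $2$ it follows from the transitivity of the elementary group on unimodular rows of length $3$ [VS, Corollary 18.1.2]; see also [MMR].

**Lemma 1.10.** *Let $x\in M_n(A_c)$ have distant cokernel $T$ with $[T]=0$, and let $g\in1+cR$ kill $T$. Then there is $\beta\in\mathrm{GL}_n(A_g)$ with $\beta\equiv1\bmod c$ and $x\beta\in\mathrm{GL}_n(A_c)$.*

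*Proof.* The free modules $x^{-1}A_c^n$ and $A_g^n$ agree over $A_{cg}$. They glue to a projective $A$-module $P$ with $A^n\subseteq P\subseteq K^n$. We have $P/A^n\cong T$ and $P/cP=(A/cA)^n$.

The patched module $\{(v,w)\in P\times A^n\mid v\equiv w\bmod c\}$ is projective over $D$, and it contains $D^n$ with quotient $T$. So it is stably free, and hence free by (Can). A basis gives matrices $\beta_1\equiv\beta_2\bmod c$ whose columns are bases of $P$ and of $A^n$. Take $\beta=\beta_1\beta_2^{-1}$. ∎

### 1.5. Zero-cycles

Let $\mathrm{SK}\subseteq K_0(D)$ be the subgroup generated by the classes $[A/\mathfrak m]$ of the closed points $\mathfrak m$ of $U$. In this subsection we solve its word problem. We may treat each factor of $A$ separately, so assume that $A$ is a domain.

A **curve** is an integral closed subscheme $Y\subseteq U$ of dimension one. Its function field $k(Y)$ is a global field. A place $v$ of $k(Y)$ is **at infinity** if it is archimedean or if $A$ does not map into its valuation ring. Every other place is centred on $U$ or on $Z$.

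Wiesend's class group is
$$\mathcal C_U=\operatorname{coker}\Big(\bigoplus_Yk(Y)^\times\longrightarrow Z_0(U)\oplus\bigoplus_Y\ \bigoplus_{v\text{ not centred on }U}k(Y)_v^\times\Big).$$
Here $Z_0(U)$ is the group of zero-cycles, and $\mathcal C_U$ carries the quotient of the direct sum topology. We use two theorems.

* **(CFT)** Let $U$ be connected, regular, and flat of finite type over $\mathbb Z$. Every open subgroup of $\mathcal C_U$ is the kernel of the surjective reciprocity map $\mathcal C_U\to\operatorname{Gal}(V/U)$ of a connected finite abelian étale cover $V\to U$. This map is given by Frobenius elements and local reciprocity maps [Wie], [KS09, §8].
* **(Cur)** Let $X'$ be regular, excellent and pure-dimensional. Suppose that a finite étale cover of a dense open subset is unramified on the normalization of every curve in $X'$ meeting that subset. Then the normalization of $X'$ in the cover is étale over $X'$ [KS10, Proposition 4.1].

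**Definition 1.11.** A connected finite abelian étale cover $V\to U$ is **split at infinity** if every place at infinity of every curve splits completely in it.

**Lemma 1.12.** *The covers that are split at infinity can be enumerated.*

*Proof.* We show that $V$ is split at infinity if and only if the following two conditions hold.

1. The map $V(\mathbb R)\to U(\mathbb R)$ is surjective.
2. For every henselian valued field $(L,\mathcal O)$, every $x\in U(L)$ with $x(A)\not\subseteq\mathcal O$ lifts to $V(L)$.

This suffices. Finite abelian étale covers can be enumerated, and (1) is decidable by Tarski's theorem. Condition (2) says that one first-order sentence follows from the axioms of henselian valued fields, so it is semi-decidable by the completeness theorem.

Condition (1) can be tested on real algebraic points, so it is equivalent to splitting at all archimedean places. Condition (2) implies splitting at the other places at infinity. It remains to prove (2) for a cover that is split at infinity.

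Let $\bar X$ be a projective closure of $X$ over $\mathbb Z$. Let $X'\to\bar X$ be a resolution of singularities that is an isomorphism over $U$ [Lip]. Let $X_\infty\subseteq X'$ be the preimage of $\bar X\setminus X$, and let $V'$ be the normalization of $X'$ in $V$.

Let $y\in X_\infty$ be a closed point. Every place of a curve that is centred at $y$ is at infinity. By (Cur), applied to $\operatorname{Spec}\mathcal O_{X',y}$, the cover $V'$ is étale over $y$. Some curve has a closure that passes through $y$ and is regular there, so the fibre over $y$ is split. Thus $V'$ is étale over a neighbourhood of $X_\infty$. By Chebotarev's theorem, it also splits over the generic points of $X_\infty$.

A point $x$ as in (2) extends to $\operatorname{Spec}\mathcal O\to X'$, and the closed point maps into $X_\infty$. Hensel's lemma gives the lift. ∎

**Lemma 1.13.** *There are a cover $V\to U$ that is split at infinity and an isomorphism $\mathrm{SK}\cong\operatorname{Gal}(V/U)$ that sends $[A/\mathfrak m]$ to $\mathrm{Frob}_{\mathfrak m}$. In particular, $\mathrm{SK}$ is finite.*

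*Proof.* Let $Y$ be a curve, with prime ideal $\mathfrak p\subseteq A$. Since $\mathfrak p_c$ is projective, there are maps $\alpha\colon\mathfrak p\to A^m$ and $\beta\colon A^m\to\mathfrak p$ with $\beta\alpha=c^M$ for some $M$.

Let $g=1+c^{M+1}r\notin\mathfrak p$, with $r\in A$. The endomorphisms $g=1+\beta(cr\alpha)$ of $\mathfrak p$ and $1+(cr\alpha)\beta$ of $A^m$ have isomorphic cokernels. By Construction 1.9, both $[\mathfrak p/g\mathfrak p]$ and $[A/gA]$ vanish. The exact sequence
$$0\to\mathfrak p/g\mathfrak p\to A/gA\to A/(\mathfrak p,g)\to0$$
then shows that the divisor of $g$ on $Y$ has class zero.

Every $f\in k(Y)^\times$ that is sufficiently close to $1$ at the places centred on $Z$ is a quotient of two such elements $g$. If there are no such places, this holds for all $f$. By weak approximation, $f\mapsto-[\operatorname{div}_Yf]$ therefore extends to a continuous homomorphism
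$$\prod_{v\text{ centred on }Z}k(Y)_v^\times\to\mathrm{SK},$$
where $\mathrm{SK}$ is discrete.

Combine these maps with the class map on $Z_0(U)$ and with the zero maps at all places at infinity. We obtain a continuous surjection $\mathcal C_U\to\mathrm{SK}$. Apply (CFT) to its kernel. ∎

**Lemma 1.14.** *If $[A/\mathfrak m]=0$, then $\mathrm{Frob}_{\mathfrak m}$ is trivial in every cover $V$ that is split at infinity.*

*Proof.* Let $J\subseteq D$ be the preimage of $\mathfrak m$. Since $D_J$ is regular of dimension $2$, we have $\operatorname{Ext}^1_D(J,D)\cong D/J$. By Serre's construction, a generator gives an extension $0\to D\to P\to J\to0$ with $P$ projective of rank $2$. Its class is $2[D]-[A/\mathfrak m]$, so $P$ is free by (Can).

Hence $J$ has two generators $(a,a')$ and $(b,b')$. The row $(a',b')$ is unimodular. Acting by $\mathrm{SL}_2(A)$, embedded diagonally, we may assume that it is $(1,0)$. Then $\mathfrak m=(a,b)$ with $(a,b)\equiv(1,0)\bmod c$. Elementary operations make this congruence hold modulo $c^N$, for any prescribed $N$.

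Let $e$ be the degree of $V$. Consider the discriminants of $e$-tuples in the integral closure of $A$ in $V$. Since $V\to U$ is étale, the ideal they generate contains some $c^N$ with $N\geq1$. At a place $v$ of any curve, centred on $Z$, the discriminant of the local extension therefore divides $c^N$, and so does its conductor. With this $N$, the local symbol of $a$ is trivial at all such places. It is also trivial at infinity.

Artin reciprocity now shows that $\operatorname{div}_Y(a)$ has trivial Frobenius for every curve $Y$ on which $b$ vanishes. As zero-cycles on $U$,
$$\mathfrak m=\sum_Y\operatorname{ord}_Y(b)\operatorname{div}_Y(a).$$
The claim follows. ∎

**Corollary 1.15.** *Given an element $z\in\mathrm{SK}$, we can decide whether $z=0$.*

*Proof.* By Lemma 1.13 and Chebotarev's theorem, $z=[A/\mathfrak m]$ for some closed point $\mathfrak m$, which we find by search. We then search in parallel for a proof that $z=0$, and for a cover that is split at infinity and has $\mathrm{Frob}_{\mathfrak m}\ne1$. The second search is possible by Lemma 1.12. By Lemmas 1.13 and 1.14, it succeeds exactly when $z\neq0$. ∎

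### 1.6. Computability of relations

We again allow $A$ to be a product.

**Theorem 1.16.** *Let $\bar A=A/cA$, let $\mathfrak u$ be as in Proposition 1.7, and put $\Delta=\det(1+\mathfrak u)$. Given distant modules $T_1,\dots,T_r$, we can compute the relations among their classes in $K_0(D)/\partial(\Delta)$.*

*Proof.* Choose $g\in1+cR$ killing all $T_j$.

*Step 1: we compute generators of $A_g^\times$.* For this step we may assume that $A$ is a domain. The generic fibre of $A_g$ is a smooth affine curve, geometrically connected over a number field $k$. Let $L$ be the group of divisors of degree zero supported on its boundary.

Enumerate principal divisors in $L$, and let $L_0$ be the span of those found so far. Stop once the following two facts have been verified.

* No non-zero torsion class of $L/L_0$ is principal. This is tested with Riemann–Roch spaces.
* The Néron–Tate pairing is positive definite on $(L/L_0)\otimes\mathbb R$. This is semi-decidable, since the pairing can be computed to any precision [BHM].

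Both hold exactly when $L_0$ is the group of all principal divisors in $L$. We obtain generators $f_1,\dots,f_m$ of $(A_g\otimes\mathbb Q)^\times/k^\times$.

Outside a computable finite set $S$ of primes of $k$, the fibres of $\operatorname{Spec}A_g$ are non-empty and the $f_i$ are units along them. So a unit of $A_g$ has the form $\lambda\prod f_i^{z_i}$ with $\lambda$ an $S$-unit. Such an element is a unit exactly when its valuations vanish along the finitely many fibre components over $S$. These conditions are linear.

*Step 2: we compare classes and divisors.* A distant module has a divisor
$$\operatorname{div}T=\sum_{\operatorname{ht}\mathfrak p=1}\operatorname{length}(T_{\mathfrak p})\,\mathfrak p,$$
whose support is disjoint from $Z$. Let $\xi$ be a formal integer combination of distant modules. If $\operatorname{div}\xi=\operatorname{div}f$ with $f\in K^\times$, then $f$ is a unit along $Z$ by normality, so it has a residue $\bar f\in\bar A^\times$. We claim:

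(a) If $[\xi]=0$, then $\operatorname{div}\xi=\operatorname{div}f$ for some $f$ with $\bar f=1$.

(b) If $\operatorname{div}\xi=\operatorname{div}f$, then $[\xi]-\partial(\bar f)\in\mathrm{SK}$.

For (a), the determinant of $[\xi]$ in $\operatorname{Pic}D$ is the line bundle of the Cartier divisor $\operatorname{div}\xi$, which is supported in $U$. If this bundle is trivial, the divisor is defined by a pair $(f_1,f_2)$ with $f_2\in A^\times$ and $\bar f_1=\bar f_2$. Take $f=f_1/f_2$.

For (b), write $f=a/b$ with $a,b\in A$ invertible modulo $c$. Then $\xi-A/aA+A/bA$ has divisor zero. Filter each module by quotients $A/\mathfrak p$, which are again distant. The primes of height one cancel, and only closed points remain.

*Step 3: we compute the lattice.* For $z\in\mathbb Z^r$ put $\xi_z=\sum z_jT_j$, and let
$$L_1=\{z\mid\operatorname{div}\xi_z=\operatorname{div}f\text{ for some }f\in A_g^\times\text{ with }\bar f\in\Delta\}.$$
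This lattice is computable by Step 1 and Proposition 1.7. By (b), the rule $z\mapsto[\xi_z]-\partial(\bar f)$ defines a homomorphism $L_1\to\mathrm{SK}$. It does not depend on the choice of $f$, because $\partial$ vanishes on $A^\times$. Its kernel is computable, since $\mathrm{SK}$ is finite and has decidable equality.

Every element of this kernel is a relation. Conversely, suppose $[\xi_z]=\partial(\delta)$ with $\delta\in\Delta$, and lift $\delta$ to $\tilde\delta\in A$. Apply (a) to $\xi_z-A/\tilde\delta A$. This gives $f$ with $\operatorname{div}f=\operatorname{div}\xi_z$ and $\bar f=\delta$. Then $f\in A_g^\times$, and $z$ lies in the kernel. ∎

## 2. The obstruction to conjugacy

In this section, $E$ is an $R$-order in $\mathcal B=\prod_iM_{n_i}(K_i)$, where the $K_i$ are finite field extensions of $F$. Moreover, $H\subseteq\mathcal B$ is a finitely generated right $E$-module with $FH=\mathcal B$. We decide whether $H$ is **principal**, that is, of the form $hE$. The strategy has three steps.

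1. Find a generator along the curve where $E$, $H$ or the surface is singular.
2. Attach to it a class in $K_0(D)$.
3. Decide whether a change of generator makes this class vanish.

### 2.1. The obstruction class

Let $A=\prod A_i$ be the integral closure of $R$ in $K=\prod K_i$, and put $\mathcal M=\prod M_{n_i}(A_i)$. By search, choose a non-zero non-unit $c\in R$ such that $A_c$ is smooth over $\mathbb Z$ and
$$c\mathcal M\subseteq E,\qquad cE\subseteq\mathcal M,\qquad H_c=\mathcal M_c.$$
Let $D$ be as in Subsection 1.4. Put $C=E/c^2E$ and $N=\bigoplus_i(A_i)_c^{n_i}$.

**Construction 2.1.** For $h\in H$ with $hE+cH=H$, we define
$$\kappa(h)=[N/hN]\in K_0(D).$$
The same formula defines $\kappa(e)$ for every $e\in E$ that is invertible modulo $c$. We have $\kappa(he)=\kappa(h)+\kappa(e)$. Moreover, $e\mapsto\kappa(e)$ induces a homomorphism $C^\times\to K_0(D)$ that factors through $K_1(C)$.

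*Correctness of the construction.* The module $H/hE$ is finitely generated over $R$, and $c$ acts invertibly on it. So it equals $\mathcal M_c/h\mathcal M_c$, which has $N/hN$ as a direct summand. Hence $N/hN$ is distant and $h\in\mathcal B^\times$. Additivity follows from the exact sequence
$$0\to N/eN\to N/heN\to N/hN\to0.$$

The definition extends to square matrices $e$ over $E$ that are invertible modulo $c$, compatibly with products and stabilization. If $e\equiv1\bmod c^2E$, then $e\equiv1\bmod c\mathcal M$, so $\kappa(e)=0$ by Construction 1.9. We obtain a homomorphism from $\mathrm{GL}(C)$ to an abelian group, and it factors through $K_1(C)$. ∎

**Lemma 2.2.** *Let $h\in H$ satisfy $hE+cH=H$. Then $H$ is principal if and only if $\kappa(h)\in\kappa(C^\times)$.*

*Proof.* If $H=h'E$, then $\kappa(h')=0$ and $h=h'e$ with $e$ invertible modulo $c$. So $\kappa(h)=\kappa(e)$.

Conversely, after replacing $h$ by some $he$, we may assume $\kappa(h)=0$. Let $g\in1+cR$ kill $H/hE$. Lemma 1.10, applied in each factor, gives $\beta\in\mathcal M_g^\times$ with $\beta\equiv1\bmod c$ and $h\beta\in\mathcal M_c^\times$. Both $\beta$ and $\beta^{-1}$ lie in $1+c\mathcal M_g\subseteq E_g$. Therefore
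$$h\beta E_g=hE_g=H_g,\qquad h\beta E_c=\mathcal M_c=H_c.$$
Since $c$ and $g$ generate the unit ideal, $h\beta E=H$. ∎

### 2.2. Deciding the obstruction

Let $\mathfrak n\subseteq C$ be the nilpotent ideal of Construction 1.3.

**Lemma 2.3.** *We can compute $f\in R$ with $R/(c,f)$ finite, and a module $\mathfrak u$ of matrices over $\bar A=A/cA$ as in Proposition 1.7, such that*
$$\kappa(1+f\mathfrak n)=\partial(\det(1+\mathfrak u)).$$

*Proof.* Let $\mathfrak N\subseteq E$ be the preimage of $\mathfrak n$. Let $\Sigma$ be the multiplicative set of all $f\in R$ for which $R/(c,f)$ is finite. Then $\Sigma^{-1}A$ is a product of semilocal principal ideal domains. Its maximal ideals come from the minimal primes over $cA$, and $\Sigma^{-1}A_c=K$.

Choose an $E$-stable $\Sigma^{-1}A$-lattice in $\bigoplus K_i^{n_i}$. The ideal $\mathfrak N$ acts nilpotently on the reduction of this lattice modulo each maximal ideal. By the Chinese remainder theorem, the lattice has a basis in which all these actions are strictly upper triangular. Let $P\in\mathcal B^\times$ be the base change. Clearing denominators, we get $f\in\Sigma$ with the following properties.

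1. The module $fP^{-1}\mathfrak NP$ lies in $\mathcal M$ and is strictly upper triangular modulo $\sqrt{cA}$.
2. The module $f\mathfrak N$ maps both $N$ and $PN$ into $N_0=N\cap PN$.

These properties can be checked on generators, so we find $P$ and $f$ by search. Let $\mathfrak u$ be the image of $fP^{-1}\mathfrak NP$ in $\mathcal M/c\mathcal M$, with the matrices padded by zeros to a common size. It is closed under products and nilpotent.

Let $e\in1+f\mathfrak N$. By (2), $e$ preserves $N_0$ and acts as the identity on $N/N_0$ and on $PN/N_0$. By the snake lemma, its cokernels on $N$, $N_0$ and $PN$ are isomorphic. Hence $\kappa(e)=\partial(P^{-1}eP)$.

By (1), the matrix $P^{-1}eP$ is unitriangular modulo the nilradical of $\bar A$. Elementary operations over $\bar A$ make it diagonal. So its class in $K_1(\bar A)$ is the class of its determinant. ∎

**Theorem 2.4.** *There is an algorithm which, given $R$, $E$ and $H$, decides whether $H$ is principal, and finds a generator if there is one.*

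*Proof.* Apply Proposition 1.4 to the $C$-module $H/c^2H$. If it certifies $H/c^2H\not\cong C$, then $H$ is not principal. Otherwise we obtain $h\in H$ with $hE+cH=H$.

The subgroup $1+f\mathfrak n$ of Lemma 2.3 has finite index in $1+\mathfrak n$, because $\mathfrak n/f\mathfrak n$ is finite. Let $e_1,\dots,e_r$ consist of coset representatives for it and of the elements given by Proposition 1.5. Since $\kappa$ factors through $K_1(C)$,
$$\kappa(C^\times)=\langle\kappa(e_1),\dots,\kappa(e_r)\rangle+\partial(\det(1+\mathfrak u)).$$
By Theorem 1.16 we can decide whether $\kappa(h)$ lies in this group. By Lemma 2.2, this decides whether $H$ is principal. A generator is then found by search. ∎

### 2.3. Conjugacy of matrices

**Corollary 2.5.** *There is an algorithm which, given $R$ and finitely generated torsion-free $R$-modules $M$ and $M'$ with endomorphisms $a$ and $b$, decides whether there is an isomorphism $x\colon M\to M'$ with $xa=bx$, and finds one if there is.*

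*Proof.* Using rational canonical forms, we test whether such an isomorphism $x_0$ exists over $F$. If not, the answer is negative. Otherwise let $\mathcal Z$ be the centralizer of $a$ in $\operatorname{End}_F(F\otimes M)$. The canonical form gives an explicit surjection
$$\pi\colon\mathcal Z\to\mathcal B=\prod_iM_{n_i}(K_i)$$
with nilpotent kernel. It has one factor for each distinct elementary divisor of $a$. If that divisor is a power of the irreducible polynomial $p_i$, then $K_i=F[y]/(p_i)$, and $n_i$ is the number of times the divisor occurs.

Compute the modules
$$\tilde E=\{e\in\operatorname{End}_R(M)\mid ea=ae\},\qquad\tilde H=\{x\in\operatorname{Hom}_R(M,M')\mid xa=bx\}.$$
Apply Theorem 2.4 to $E=\pi(\tilde E)$ and $H=\pi(x_0^{-1}\tilde H)$.

Suppose that an isomorphism $x$ exists. Then $\tilde H=x\tilde E$, so $H$ is principal. Moreover, every $x'\in\tilde H$ whose image generates $H$ is an isomorphism. Indeed, $x'=xe$ with $\pi(e)\in E^\times$, and $e$ is a unit because $\tilde E\to E$ has nilpotent kernel.

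So the answer is negative if $H$ is not principal. If it is principal, we lift one generator to $\tilde H$ and test whether the lift is an isomorphism. ∎

The Main Theorem is the case $M=M'=R^n$. The case $a=b=0$ gives the following.

**Corollary 2.6.** *Isomorphism of finitely generated torsion-free modules, and in particular of vector bundles, is decidable uniformly over all finitely generated domains of characteristic $0$ and dimension $2$.*

## 3. Conclusion and outlook

Conjugacy over an arithmetic surface is governed by norm equations along the singular curve, by divisor classes, and by a finite group of zero-cycles. Each of these is computable uniformly in the surface. Our algorithm uses unbounded searches at several points, and we claim no bound on its running time.

The proof of Corollary 2.5 also decides simultaneous conjugacy of tuples, provided that the common centralizer over $F$, modulo its radical, is a product of matrix algebras over fields. For general tuples, division algebras over $F$ appear, and we have no substitute for (Can) in that setting.

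Characteristic zero enters through (CFT) and through the computation of units in Theorem 1.16. A version for $\mathbb F_q[x,y]$ along these lines would need class field theory with wild ramification in Lemma 1.13.
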